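\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\An}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\bone}{\mathbf 1}
\newcommand{\ep}{\hfill\ensuremath{\Box}}
\numberwithin{equation}{section}

\title[Potts models with random couplings]{Planar Potts models with random couplings: continuity of the spontaneous magnetization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ferromagnetic $q$-state Potts model on the square lattice with independent, identically distributed couplings. For constant couplings and $q>4$, the spontaneous magnetization jumps at the critical temperature. We show that it is continuous, for every $q$, as soon as the law of the couplings is not a point mass. No moment or self-duality assumption is made, and dilution is allowed. The absence of latent heat in this setting is a theorem of Aizenman and Wehr, and Chayes and Shtengel deduced from it that the magnetization vanishes at self-dual points. The main step of our proof is a finite-size characterization of the ordered phase, valid for the random-cluster model with any real $q>1$.
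\end{abstract}

\maketitle

\section{Introduction}

Suppose that a lattice ferromagnet undergoes a first-order phase transition, and that its couplings are then perturbed by frozen impurities. Imry and Wortis \cite{IW} and Hui and Berker \cite{HB}, extending the argument of Imry and Ma \cite{IM}, predicted that in two dimensions an arbitrarily weak perturbation makes the transition continuous. The standard test case is the $q$-state Potts model (see, e.g., \cite{CJ}). Without disorder, its transition on $\ZZ^2$ is continuous for $q\le4$ \cite{DST}, whereas for $q>4$ both the energy and the magnetization jump \cite{DGHMT}.

\medskip

The rigorous work on this prediction addresses the two jumps separately. The jump of the \emph{energy} was excluded by Aizenman and Wehr \cite{AW}, and quantitative versions of their theorem can be found in \cite{DHP}, \cite{Round}. Less is known about the \emph{magnetization}, which is not conjugate to the random parameter. Chayes and Shtengel \cite{CS} showed that it vanishes at a self-dual point, where order would force the primal and the dual model to percolate simultaneously. Most coupling laws, including bond dilution, have no self-dual point at positive temperature. For $q=2$ and weak bounded disorder, the critical point is studied in \cite{OAI}. For general $q$ and general coupling laws, to the best of our knowledge, a jump of the magnetization has not been ruled out.

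\medskip

In this paper we rule it out for every $q$ and every non-degenerate law (Theorem \ref{thm:potts}). The difficulty is the following. The theorem of \cite{AW} says that the free and the wired random-cluster measures agree in infinite volume. It does not say that they are close in the middle of a box, at a scale comparable to the size of the box, and this is what a finite-size criterion for order requires. Our main contribution is to show that such a criterion holds whenever the magnetization is positive (Theorem \ref{thm:finite}).

\medskip

Several ingredients are taken from earlier work. The comparison of a boundary free energy with the effect of a small change of the disorder is the mechanism of \cite{IM}, \cite{AW}. The idea of strengthening this comparison through the tortuosity of random curves, in the sense of Aizenman and Burchard \cite{AB}, was introduced for the random field Ising model by Ding and Xia \cite{DX}; see also \cite{AHP}, and \cite{AP} for a preceding polynomial bound. We also use the general crossing theorem of K\"ohler-Schindler and Tassion \cite{KST}. The arguments for the random field model do not apply directly, because a random-cluster boundary condition acts through connections and is not controlled by the edges near a cut. We deal with this in two ways: by a first-passage estimate in which rare large clusters serve as shortcuts, and by perturbing the disorder in large blocks rather than edge by edge.

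\section{Main results}

Let $J_e$, indexed by the edges of $\ZZ^2$, be i.i.d.\ random variables in $[0,\infty)$. For an integer $q\ge2$ and $\beta\ge0$, let $\mu_{\beta,J}$ be the Gibbs measure on $\{1,\ldots,q\}^{\ZZ^2}$ with the Hamiltonian $-\sum_{e=xy}J_e\bone_{\{\sigma_x=\sigma_y\}}$ and the inverse temperature $\beta$, obtained with the constant boundary condition $1$. The \emph{spontaneous magnetization} is
\[
m(\beta):=\EE\big[\mu_{\beta,J}(\sigma_0=1)\big]-1/q .
\]

\begin{theorem}\label{thm:potts}
Suppose that $J_e$ is not almost surely constant. Then, for every integer $q\ge2$, the function $m$ is continuous on $[0,\infty)$. In particular, if $\beta_c:=\inf\{\beta:m(\beta)>0\}$ is finite, then $m(\beta_c)=0$.
\end{theorem}

We derive this from a statement about the random-cluster model. From now on, $q>1$ is a fixed real number. An \emph{environment} is a family $p=(p_e)$ of numbers in $[0,1]$. For a finite edge set $G$ and $b\in\{0,1\}$, let
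\[
\phi^b_{G,p}(\omega):=\frac1{Z^b_{G,p}}\;q^{k^b(\omega)}\prod_{e\in G}p_e^{\omega_e}(1-p_e)^{1-\omega_e},\qquad \omega\in\{0,1\}^G,
\]
where $k^b(\omega)$ counts the open clusters meeting the endpoints of $G$ when all edges outside $G$ are given the state $b$. These are the \emph{free} ($b=0$) and the \emph{wired} ($b=1$) measures, and $\phi^b_p$ denotes their limit as $G$ exhausts $\ZZ^2$. We often omit the subscript $p$. Under $\PP$, the $p_e$ are i.i.d.\ with a law $\nu$ on $[0,1]$, and
\[
\theta(\nu):=\EE\big[\phi^1(0\leftrightarrow\infty)\big].
\]

\begin{theorem}\label{thm:cont}
The map $\nu\mapsto\theta(\nu)$ is continuous, with respect to weak convergence, at every $\nu$ that is not a point mass.
\end{theorem}

By \cite{DGHMT}, point masses cannot be included when $q>4$. Note that Theorem \ref{thm:cont} also gives continuity in the concentration of a diluted model.

\medskip

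Upper semicontinuity of $\theta$ is elementary, and lower semicontinuity rests on the next result. Write $\Lambda_r(x):=x+[-r,r]^2$ and identify a box with its set of edges. Let $\cO_r(x)$ be the event that some open circuit in $\Lambda_{2r}(x)\setminus\Lambda_r(x)$ surrounds $\Lambda_r(x)$. We omit $x$ when $x=0$.

\begin{theorem}\label{thm:finite}
If $\nu$ is not a point mass and $\theta(\nu)>0$, then
\begin{equation}\label{eq:finite}
\limsup_{n\to\infty}\,\EE\big[\phi^0_{\Lambda_{8n}}(\cO_n)\big]=1 .
\end{equation}
\end{theorem}

The proof is by contradiction, and it yields no modulus of continuity.

\medskip

In Section \ref{sec:free} we study the difference between the wired and the free free energies, together with random perturbations of the environment. Section \ref{sec:cross} reduces Theorem \ref{thm:finite} to showing that the cost of an open circuit under free boundary conditions does not diverge. Section \ref{sec:rich} produces arbitrarily large scales at which this cost is bounded with a probability bounded away from zero. Section \ref{sec:decay} shows that every such scale is followed by another one, at which the typical cost is halved, and completes the proofs.

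\section{Boundary free energy}\label{sec:free}

We use freely the FKG inequality, the domain Markov property, the monotonicity in $p$, in $G$ and in the boundary condition, and the tail triviality of $\phi^1_p$ (see \cite{Gri}). We also use planar duality: the dual of $\phi^1_{G,p}$ is the free measure on the dual edges, with the parameters $q(1-p_e)/(p_e+q(1-p_e))$. A \emph{dual circuit} is a circuit of the dual lattice that crosses only closed edges.

\medskip

For an edge set $E$, let $p^E$ and $p_E$ be obtained from $p$ by setting the parameters on $E$ to $1$ and to $0$, respectively. The \emph{cost} in $G$ of a non-empty increasing event $\cE$ depending on $G$ is
\[
c_G(\cE):=\min_{E\subset G}\big(|E|\log q-\log\phi^0_{G,p^E}(\cE)\big)\le-\log\phi^0_{G,p}(\cE).
\]
It is finite and non-increasing in $G$, $p$ and $\cE$. By the FKG inequality,
\begin{equation}\label{eq:subadd}
c_{G\cup G'}(\cE\cap\cE')\le c_G(\cE)+c_{G'}(\cE').
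\end{equation}
Let $\An_r$ be the set of edges of $\Lambda_{2r}$ with no endpoint in $\Lambda_r$. We put $T_r:=c_{\An_r}(\cO_r)$ and define the same quantity for the dual model by
\[
T^*_r:=\min_{E\subset\An_r}\big(|E|\log q-\log\phi^1_{\An_r,p_E}(\text{a dual circuit surrounds }\Lambda_r)\big).
\]
Finally, for a box $\Lambda$ we let
\[
X_\Lambda(p):=\log Z^1_{\Lambda,p}-\log Z^0_{\Lambda,p}.
\]

\begin{lemma}\label{le:X}
Let $B\subset\Lambda'\subset\Lambda$ be boxes, and let $p\le p'$ agree outside $B$. Let $\cO$, respectively $\cO^*$, be the event that an open, respectively dual, circuit in $\Lambda'$ surrounds $B$.
\begin{enumerate}[(a)]
\item Raising a single parameter $p_e$, $e\in\Lambda$, by $a$ increases $X_\Lambda$ by at least $a\,\delta_e$ and at most $\log q$. Here $\delta_e$ does not depend on $p_e$, and
\[
\delta_e\ge q^{-2}\big(\phi^1_\Lambda(\omega_e)-\phi^0_\Lambda(\omega_e)\big)\ge0 .
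\]
\item For every event $\cE$ depending on $B$,
\[
e^{X_\Lambda(p_B)-X_\Lambda(p)}\,\phi^0_{\Lambda,p}(\cE)\le\phi^1_{\Lambda,p}(\cE)\le e^{X_\Lambda(p^B)-X_\Lambda(p)}\,\phi^0_{\Lambda,p}(\cE).
\]
\item $X_\Lambda(p')-X_\Lambda(p)\le-\log\max\big(\phi^0_{\Lambda,p}(\cO),\,\phi^1_{\Lambda,p'}(\cO^*)\big)$.
\item $X_\Lambda(p')-X_\Lambda(p)\ge X_{\Lambda'}(p')-X_{\Lambda'}(p)+\log\phi^1_{\Lambda,p}(\cO)+\log\phi^0_{\Lambda,p'}(\cO^*)$.
\item If $B=\Lambda_r$ and $\Lambda=\Lambda_{2r}$, then $X_\Lambda(p')-X_\Lambda(p)\le T_r\wedge T_r^*$.
\end{enumerate}
\end{lemma}

The perturbations we need have the following form. Consider $M$ finite edge sets, called \emph{blocks}, each of which meets at most $H$ blocks, itself included. With every block we associate a Markov kernel $Q$ on environments that reads and changes only the parameters in the block, never lowers them, and satisfies $\PP Q\le\alpha^{-1}\PP$, for some $\alpha\in(0,1]$. Every block carries an independent Poisson clock of rate $1$, and its kernel is applied whenever the clock rings. Starting from an environment of law $\PP$, we obtain a non-decreasing process $p(t)$, $t\ge0$.

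\begin{lemma}\label{le:tilt}
Let $0<A\le\sqrt M/2$ and $t\le A\alpha/(8H\sqrt M)$. For every measurable set $\cG$ of environments, the probability of $\{p(t)\in\cG\}$ is at most $e^{A^2/2}\,\PP(\cG)^{1/2}$. If $A\le1$, it differs from $\PP(\cG)$ by at most $A$.
\end{lemma}

\smallskip

\noindent\textbf{Proof of Lemma \ref{le:X}. Step 1.} As a function of $p_e$, the partition function $Z^b_{\Lambda,p}$ is proportional to $1-p_e+p_e\zeta^b$. Here $\zeta^b=q^{-1}+(1-q^{-1})\pi^b$, and $\pi^b$ is the probability, with $p_e$ set to $0$, that the endpoints of $e$ are connected (possibly through the boundary, if $b=1$). Thus, $q^{-1}\le\zeta^0\le\zeta^1\le1$, and the total increase of $X_\Lambda$ as $p_e$ runs from $0$ to $1$ is $\log(\zeta^1/\zeta^0)\le\log q$. Moreover,
\[
\partial_u\partial_\zeta\log(1-u+u\zeta)=(1-u+u\zeta)^{-2}\ge1,
\]
and $\phi^b_\Lambda(\omega_e)=p_e\zeta^b/(1-p_e+p_e\zeta^b)$ is a $q^2$-Lipschitz function of $\zeta^b$. This gives (a) with $\delta_e:=\zeta^1-\zeta^0$.

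For $\eta\in\{0,1\}^B$, let $p_\eta$ equal $\eta$ on $B$ and $p$ elsewhere. Then
\[
\phi^1_{\Lambda,p}(\omega|_B=\eta)=e^{X_\Lambda(p_\eta)-X_\Lambda(p)}\,\phi^0_{\Lambda,p}(\omega|_B=\eta),
\]
and (b) follows from the monotonicity of $X_\Lambda$.

\medskip

\noindent\textbf{Step 2.} Let $F\ge0$ be increasing and depend on $B$. Given the outermost circuit realizing $\cO$, the configuration inside it follows a wired measure. Given the outermost circuit realizing $\cO^*$, it follows a free measure. Hence, for $b\in\{0,1\}$,
\begin{equation}\label{eq:shield}
\phi^b_\Lambda(F\bone_{\cO})\ge\phi^b_\Lambda(\cO)\,\phi^1_{\Lambda'}(F),\qquad
\phi^b_\Lambda(F\bone_{\cO^*})\le\phi^b_\Lambda(\cO^*)\,\phi^0_{\Lambda'}(F).
\end{equation}
By continuity, it suffices to prove (c) and (d) for parameters in $(0,1)$. We take
\[
F=\prod_{e\in B}\Big(\frac{p'_e}{p_e}\Big)^{\omega_e}\Big(\frac{1-p'_e}{1-p_e}\Big)^{1-\omega_e},
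\]
so that $X_\Lambda(p')-X_\Lambda(p)=\log\phi^1_{\Lambda,p}(F)-\log\phi^0_{\Lambda,p}(F)$, and likewise for $\Lambda'$. Since $\phi^b_{\Lambda,p}(F\bone_{\cO^*})=\phi^b_{\Lambda,p}(F)\,\phi^b_{\Lambda,p'}(\cO^*)$, the bounds \eqref{eq:shield} yield
\[
\phi^b_{\Lambda,p}(F)\ge\phi^b_{\Lambda,p}(\cO)\,\phi^1_{\Lambda',p}(F),\qquad
\phi^b_{\Lambda,p}(F)\,\phi^b_{\Lambda,p'}(\cO^*)\le\phi^0_{\Lambda',p}(F).
\]
The first inequality with $b=1$ and the second with $b=0$ give (d). The other two choices give (c), because $\phi^1_{\Lambda'}(F)\ge\phi^1_\Lambda(F)$ and $\phi^0_{\Lambda'}(F)\le\phi^0_\Lambda(F)$.

For (e), let $E\subset\An_r$. By (a) and (c),
\[
X_\Lambda(p')-X_\Lambda(p)\le|E|\log q+X_\Lambda((p')^E)-X_\Lambda(p^E)\le|E|\log q-\log\phi^0_{\An_r,p^E}(\cO_r).
\]
Minimizing over $E$ gives the bound $T_r$. The same computation with $(p')_E$ and $p_E$ gives the bound $T_r^*$. \ep

\medskip

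\noindent\textbf{Proof of Lemma \ref{le:tilt}.} Let $\Pi$ be the set of rings up to time $t$, and $f_\Pi$ the conditional density of $p(t)$ with respect to $\PP$. The unconditional density $f$ satisfies $\EE[f^2]=\EE[f_\Pi f_{\Pi'}]$, with an independent copy $\Pi'$ of $\Pi$. Call two rings adjacent if their blocks meet. Given $\Pi$ and $\Pi'$, the integral of $f_\Pi f_{\Pi'}$ factorizes over the connected components of $\Pi\cup\Pi'$. A single ring contributes $1$, and a component of $k\ge2$ rings contributes at most $\alpha^{-k}$.

We bound the product by the sum of $\prod\alpha^{-k}$ over all families of disjoint connected sets of $k\ge2$ rings. By Cayley's formula, there are at most $Mk^{k-2}H^{k-1}$ connected ordered $k$-tuples of blocks. Since $\Pi\cup\Pi'$ is a Poisson process,
\[
\EE[f^2]\le\exp\bigg(\sum_{k\ge2}\frac{(2t/\alpha)^k}{k!}\,Mk^{k-2}H^{k-1}\bigg)
\le\exp\bigg(M\sum_{k\ge2}\Big(\frac{eA}{4\sqrt M}\Big)^k\bigg)\le e^{A^2}.
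\]
Both claims follow from the Cauchy--Schwarz inequality. \ep

\section{Crossing estimates}\label{sec:cross}

Call a bond percolation measure on $\ZZ^2$ \emph{symmetric} if it is invariant under all lattice translations, rotations and reflections. Theorem 1 of \cite{KST} states the following. For every $\varrho\ge1$ there is a homeomorphism $\psi_\varrho$ of $[0,1]$, with $\psi_\varrho(0)=0$, such that every symmetric positively associated measure $\mathbf P$ satisfies
\[
\mathbf P(\mathcal C(\varrho n,n))\ge\psi_\varrho\big(\mathbf P(\mathcal C(n,\varrho n))\big),\qquad n\ge1,
\]
where $\mathcal C(a,b)$ is the event that $[-a,a]\times[-b,b]$ is crossed from left to right.

Let $\cA_s(x):=\{\Lambda_s(x)\leftrightarrow\partial\Lambda_{2s}(x)\}$. This event forces a short crossing of one of four $s\times4s$ rectangles, and four long crossings produce a circuit. Therefore,
\begin{equation}\label{eq:rsw}
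\mathbf P(\cO_{2s})\ge\psi\big(\mathbf P(\cA_s)\big),\quad s\ge2,\qquad\text{where }\psi(u):=\psi_{12}(u/4)^4 .
\end{equation}

\begin{definition}\label{def:rich}
For $\alpha\in(0,1/4]$, a positive integer $g$ is an \emph{$\alpha$-rich scale} if
\[
\PP\big(\phi^0_{\Lambda_{g/\alpha}}(\cO_{2g})\ge\alpha\big)\ge\alpha .
\]
\end{definition}

The first two lemmas apply \eqref{eq:rsw} to the wired and to the free measures. We write
\[
h_r(x):=-\log\phi^1(\cO_r(x)).
\]
This is a non-increasing function of $p$, and it dominates the same quantity for the wired measure in any box containing $\Lambda_{2r}(x)$.

\begin{lemma}\label{le:wired}
If $\theta(\nu)>0$, then $h_r\to0$ in probability as $r\to\infty$.
\end{lemma}

\begin{lemma}\label{le:free}
For $b>0$ and $\lambda\ge2$ there is an $\alpha=\alpha(b,\lambda)>0$ such that every integer $s\ge2$ with $\EE[\phi^0_{\Lambda_{\lambda s}}(\cA_s)]\ge b$ is $\alpha$-rich.
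\end{lemma}

\smallskip

\noindent\textbf{Proof of Lemma \ref{le:wired}.} The averaged measure $\mathbf P:=\EE[\phi^1(\cdot)]$ is symmetric. It is positively associated, because $\phi^1_p$ is positively associated and increasing in the independent variables $p_e$. The same is true of its dual. By tail triviality and the ergodicity of $\PP$, an infinite cluster exists $\mathbf P$-almost surely. Hence, the probability that a dual circuit surrounds $\Lambda_r$ tends to $0$. By \eqref{eq:rsw} for the dual measure, so does the probability of the dual version of $\cA_s$ as $s\to\infty$. If $\cO_r$ fails, then one of a bounded number of translates of the latter event occurs, with $s=\lfloor r/4\rfloor$. \ep

\medskip

\noindent\textbf{Proof of Lemma \ref{le:free}.} We construct a symmetric measure that lies between the free measures of two boxes. Fix $p$, and run a configuration $\omega^\Lambda$ in every box $\Lambda$, started from all edges closed. Let $\pi^\Lambda_e$ equal $p_e$ if the endpoints of $e$ are connected in $\omega^\Lambda$ off $e$, and $p_e/(p_e+q(1-p_e))$ otherwise. Each edge has two Poisson clocks of rate $1$, common to all boxes, whose rings carry uniform marks $u\in[0,1]$. At a ring of the first clock, $e$ is opened in all boxes with $u<\pi^\Lambda_e$. At a ring of the second, $e$ is closed in all boxes with $u>\pi_e^\Lambda$.

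For any finite family of boxes, this is a monotone Markov chain that jumps only between comparable states. By Harris' theorem \cite{Har}, such a chain preserves positive association. Its law increases in time. The limit is a positively associated family $(\omega^\Lambda)$ in which $\omega^\Lambda$ has the law $\phi^0_{\Lambda,p}$ and $\omega^\Lambda\le\omega^{\Lambda'}$ for $\Lambda\subset\Lambda'$. Its law is increasing in $p$, so it remains positively associated after averaging over $p$.

Let $\widetilde\omega$ be the union of $\omega^{\Lambda_{\lambda s}(x)}$ over $x\in\ZZ^2$. Its averaged law is symmetric and positively associated. It dominates $\omega^{\Lambda_{\lambda s}}$, and on $\Lambda_{4s}$ it is dominated by $\omega^{\Lambda_{(4+2\lambda)s}}$. Hence, \eqref{eq:rsw} gives $\EE[\phi^0_{\Lambda_{(4+2\lambda)s}}(\cO_{2s})]\ge\psi(b)$, and we may take $\alpha=(\psi(b)/2)\wedge(4+2\lambda)^{-1}$. \ep

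\medskip

Next, we introduce the typical cost of a circuit. For a small absolute constant $\varepsilon_0\in(0,1/10)$, fixed in the following lemma, let
\[
W_s(x):=c_{\Lambda_{8s}(x)}(\cO_s(x)),\qquad w(s):=\inf\{w\ge0:\PP(W_s>w)\le\varepsilon_0\}.
\]
Then $\PP(W_s>w(s))\le\varepsilon_0\le\PP(W_s\ge w(s))$.

\begin{lemma}\label{le:ring}
If $\varepsilon_0$ is small enough, then $\PP(T_{Ks}>100Kw(s))\to0$ as the integer $K$ tends to infinity, uniformly in $s$.
\end{lemma}

\begin{lemma}\label{le:reduce}
If $\theta(\nu)>0$ and $\liminf_{s\to\infty}w(s)<\infty$, then \eqref{eq:finite} holds.
\end{lemma}

We rely on two planar facts. First, if $x,y$ are nearest neighbors in $r\ZZ^2$, then any circuits realizing $\cO_r(x)$ and $\cO_r(y)$ intersect, since their interiors overlap and neither contains the other. Thus, along a nearest-neighbor circuit of $r\ZZ^2$ that surrounds a box at sup-distance more than $2r$, these events produce an open circuit around that box. Second, a set of sites that meets every $*$-path across a square annulus contains a nearest-neighbor circuit around it. (A $*$-path may use diagonal steps.)

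\medskip

\noindent\textbf{Proof of Lemma \ref{le:ring}.} Consider the sites $x\in s\ZZ^2$ with $(K+9)s\le|x|_\infty\le(2K-8)s$, and call $x$ good if $W_s(x)\le w(s)$. These events have a bounded range of dependence. Take $\varepsilon_0$ small and $K\ge100$. By a Peierls estimate, outside an event of probability exponentially small in $K$, every $*$-path across this annulus contains at least $K/4$ good sites.

For a good site, count the minimal number of good sites on a $*$-path joining it to the inner side. For each $i\le K/4$, the good sites with count $i$ meet every crossing $*$-path. This gives $\lfloor K/4\rfloor$ disjoint circuits of good sites, one of which has at most $100K$ sites. It remains to apply \eqref{eq:subadd}. \ep

\medskip

We fix an absolute $K_0$ such that the probability in Lemma \ref{le:ring} is at most $\varepsilon_0/16$ for $K\ge K_0$. Since $W_{Ks}\le T_{Ks}$,
\begin{equation}\label{eq:growth}
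w(Ks)\le100Kw(s),\qquad K\ge K_0 .
\end{equation}

\smallskip

\noindent\textbf{Proof of Lemma \ref{le:reduce}.} Parts (b) and (e) of Lemma \ref{le:X}, with $B=\Lambda_{4n}$, give
\[
\phi^0_{\Lambda_{8n}}(\cO_n^c)\le e^{T_{4n}}\,\phi^1_{\Lambda_{8n}}(\cO_n^c)\le e^{T_{4n}}h_n .
\]
Let $n=Ks$, and let $s\to\infty$ along a sequence on which $w(s)$ is bounded. By Lemma \ref{le:wired}, the right-hand side tends to $0$ in probability on the event $\{T_{4n}\le400Kw(s)\}$. By Lemma \ref{le:ring}, this event has probability close to $1$ when $K$ is large. \ep

\section{Existence of rich scales}\label{sec:rich}

This section contains the only use of the assumption that $\nu$ is not a point mass.

\begin{proposition}\label{prop:rich}
If $\nu$ is not a point mass and $\theta(\nu)>0$, then, for some $\alpha>0$, there are arbitrarily large $\alpha$-rich scales.
\end{proposition}

Throughout the section we suppose that the hypotheses hold and the conclusion fails. By Lemma \ref{le:free},
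\begin{equation}\label{eq:poor}
\lim_{s\to\infty}\EE\big[\phi^0_{\Lambda_{\lambda s}}(\cA_s)\big]=0\quad\text{for every }\lambda\ge2 .
\end{equation}
Let $K\ge8$ be a large absolute integer and $g$ a large multiple of $K$, both chosen in the proof of Lemma \ref{le:infl}. We put $L_j:=16gK^j$, $B_j:=\Lambda_{L_j/8}$, and
\[
b_j:=\EE\big[\phi^0_{\Lambda_{2L_{j+1}}}(\cA_{L_j/4})\big],\qquad
v_j:=\EE\big[\phi^1_{\Lambda_{2L_{j+1}}}(\cO_{L_j/4}^c)\big],\qquad \epsilon_j:=b_j+v_j .
\]
By \eqref{eq:poor} and Lemma \ref{le:wired}, $\epsilon_j\to0$, and $\sup_j\epsilon_j$ is small when $g$ is large. We measure the influence of the boundary by
\[
\Delta_j(x):=\phi^1_{\Lambda_{L_j}(x)}(\cO_g(x))-\phi^0_{\Lambda_{L_j}(x)}(\cO_g(x)),\qquad j\ge0,
\]
a disordered version of the mixing rate of \cite{DM}. It takes values in $[0,1]$ and is non-increasing in $j$.

The series $\sum_j\epsilon_j$ may diverge. The next two lemmas show that the influence then decays more slowly than the cost, per unit length, of the cheaper of an open and a dual circuit.

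\begin{lemma}\label{le:infl}
There are constants $c_1,C_1\in(0,\infty)$ such that, with probability tending to $1$ as $J\to\infty$, the average of $\Delta_J$ over $B_J$ is at least $c_1\exp(-C_1\sum_{j=1}^{J-1}\epsilon_j)$.
\end{lemma}

\begin{lemma}\label{le:short}
For every $a<\infty$ there is a $C<\infty$ such that, for all $J\ge1$,
\[
\EE[T_{L_J/4}]\le CL_J\exp\Big(-a\sum_{j=1}^{J-1}b_j\Big),\qquad
\EE[T^*_{L_J/4}]\le CL_J\exp\Big(-a\sum_{j=1}^{J-1}v_j\Big).
\]
\end{lemma}

\smallskip

\noindent\textbf{Proof of Lemma \ref{le:infl}. Step 1.} Let $j\ge1$ and $x\in B_j$, and abbreviate $f^b_i:=\phi^b_{\Lambda_{L_i}(x)}(\cO_g(x))$. We have
\[
\Lambda_{L_{j-1}}(x)\subset\Lambda_{L_j/4},\qquad\Lambda_{L_j/2}\subset\Lambda_{L_j}(x),\qquad\Lambda_{L_{j+1}}(x)\subset\Lambda_{2L_{j+1}}.
\]
Consider the free measure on $\Lambda_{L_{j+1}}(x)$. Given that $\cA_{L_j/4}$ fails, the probability of $\cO_g(x)$ is at most $f^0_j$, by \eqref{eq:shield}. Given $\cA_{L_j/4}$, it is at most $f^1_{j-1}$, since this event does not depend on the edges of $\Lambda_{L_j/4}$. Hence,
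\[
f^0_{j+1}-f^0_j\le\phi^0_{\Lambda_{2L_{j+1}}}(\cA_{L_j/4})\,\Delta_{j-1}(x).
\]
Conditioning the wired measure on $\cO_{L_j/4}$ and on its complement, we get in the same way $f^1_j-f^1_{j+1}\le\phi^1_{\Lambda_{2L_{j+1}}}(\cO^c_{L_j/4})\,\Delta_{j-1}(x)$. Therefore,
\begin{equation}\label{eq:rec}
0\le D_j(x):=\Delta_j(x)-\Delta_{j+1}(x)\le\xi_j\,\Delta_{j-1}(x),\qquad x\in B_j,
\end{equation}
with a random variable $\xi_j\in[0,1]$ that does not depend on $x$ and satisfies $\EE[\xi_j]\le\epsilon_j$.

\medskip

\noindent\textbf{Step 2.} Set $\Delta_{-2}=\Delta_{-1}:=1$, and define $D_{-1},D_0$ as in \eqref{eq:rec}. Let $m_j:=\EE[\Delta_j(0)]$. Let $d_j$ be the $L^2$ norm of the average of $D_j$ over $B_j$, and $\sigma_j$ the standard deviation of the average of $\Delta_{j-1}$ over $B_j$. Averaging \eqref{eq:rec} and using $\EE[\xi_j^2]\le\epsilon_j$, we find
\begin{equation}\label{eq:md}
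m_j-m_{j+1}\le\epsilon_jm_{j-1}+\sqrt{\epsilon_j}\,\sigma_j,\qquad d_j\le\sqrt{\epsilon_j}\,m_{j-1}+\sigma_j,\qquad j\ge1 .
\end{equation}
For $-1\le i<j$, cover $B_j$ by $O(K^{2(j-i)})$ disjoint translates of $B_i$. The restriction of the non-negative field $D_i$ to one of them is independent of its restriction to each of the others, with $O(K^2)$ exceptions. Consequently, with an absolute constant $C_0$,
\begin{equation}\label{eq:var}
\text{the average of $D_i$ over $B_j$ has standard deviation at most }C_0K^{i+1-j}d_i .
\end{equation}

We now fix $K\ge64C_0$ and put $a_i:=d_i/m_{i-1}$ and $u_j:=\sigma_j/m_{j-1}$. Suppose that $j\ge1$ and that $m_{i+1}\ge m_i/2$ for all $i<j$. Since $\Delta_{j-1}=1-\sum_{i=-1}^{j-2}D_i$, the bounds \eqref{eq:md} and \eqref{eq:var} give
\begin{equation}\label{eq:system}
u_j\le\sum_{i=-1}^{j-2}4^{i-j}a_i,\qquad a_j\le\sqrt{\epsilon_j}+u_j,\qquad m_{j+1}\ge m_j\big(1-3(\epsilon_j+u_j^2)\big).
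\end{equation}
The event $\cO_g$ implies one of a bounded number of translates of $\cA_{\lfloor g/4\rfloor}$. Thus, $\Delta_1(0)\to1$ in probability as $g\to\infty$, by \eqref{eq:poor} and Lemma \ref{le:wired}. We choose $g$ so that $m_1\ge1/2$ and all of $a_{-1}$, $a_0$, $\sqrt{\epsilon_j}$ are at most $1/10$. As $\sum_{l\ge2}4^{-l}=1/12$, induction shows that $a_j\le1/5$, $m_{j+1}\ge m_j/2$ and \eqref{eq:system} hold for all $j\ge1$.

\medskip

\noindent\textbf{Step 3.} The first two inequalities in \eqref{eq:system} imply $a_j\to0$. By Young's convolution inequality, they also imply $\sum_{j<J}u_j^2\le1+\sum_{j<J}\epsilon_j$. The third inequality then yields
\[
m_J\ge2c_1\exp\Big(-C_1\sum_{j=1}^{J-1}\epsilon_j\Big)
\]
with absolute constants $c_1,C_1$. By \eqref{eq:var}, the standard deviation of the average of $\Delta_J$ over $B_J$ is at most $4C_0m_J\sum_{i<J}(2/K)^{J-1-i}a_i=o(m_J)$. Chebyshev's inequality finishes the proof. \ep

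\medskip

\noindent\textbf{Proof of Lemma \ref{le:short}.} We prove the first bound. The only inputs are $b_j\to0$ and the definition of $b_j$. The second bound follows from the same argument in the dual model, in which $v_j$ is the averaged probability of crossing the corresponding annulus under free boundary conditions.

Call a pair $(\ell,\kappa)$ \emph{admissible} if
\[
\EE\big[c_{U_\ell(x,y)}(x\leftrightarrow y)\big]\le\kappa|x-y|\qquad\text{for all }x,y\in\ZZ^2\text{ with }|x-y|\ge\ell .
\]
Here $|\cdot|$ is the Euclidean norm, and $U_\ell(x,y)$ consists of the edges within distance $\ell$ of the segment $[x,y]$. Taking for $E$ a lattice path, we see that $(\ell,2\log q)$ is admissible for $\ell\ge2$. Admissibility is preserved when $\ell$ increases.

\medskip

\noindent\textbf{Step 1.} We claim that there is a $c_2=c_2(K)>0$ with the following property. Fix a large $N$, let $j$ be large depending on $N$, and write $r:=L_j$ and $\ell:=\lfloor r/10^4\rfloor$. If $(\ell,\kappa)$ is admissible, $\kappa\ge r^{-1/2}$ and $b_j\ge1/r$, then
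\begin{equation}\label{eq:gain}
\big(N^2r,\ \kappa(1-c_2Nb_j)\big)\quad\text{is admissible.}
\end{equation}

Cover $\partial\Lambda_{r/4}$ and $\partial\Lambda_{r/2}$ by a bounded number of boxes of radius $\ell$ centered on them. This gives a vector $\zeta\in\ZZ^2$ with $r/4\le|\zeta|\le2r$ such that
\[
\EE\big[\phi^0_{\Lambda_{3Kr}}(\Lambda_\ell\leftrightarrow\Lambda_\ell(\zeta))\big]\ge2b',
\]
where $b'$ is an absolute constant times $b_j$. First, let $N^2r/2\le|x-y|\le3N^2r$. After a lattice rotation, we may assume that the component of $\zeta$ in the direction of $y-x$ is at least $r/6$. For $z\in\ZZ^2$, the increasing event
\[
\phi^0_{\Lambda_{3Kr}(z)}\big(\Lambda_\ell(z)\leftrightarrow\Lambda_\ell(z+\zeta)\big)\ge b'
\]
has probability at least $b'$. We intersect it with an independent coin toss, so that the probability becomes exactly $b'$, and we call $z$ \emph{useful} if both succeed.

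Choose $N'$ lattice points, at mutual distances at least $10Kr$, that project onto the middle third of $[x,y]$ and lie at distances between $Nr/200$ and $Nr/100$ from it. We can arrange that $c(K)N^3\le N'\le N^3$. For large $N$, the events that these points are useful are independent of each other and of the environment in $U_\ell(x,y)$.

\medskip

\noindent\textbf{Step 2.} With each chosen point $z$ we associate ten segments. These are the sides of the squares $\partial\Lambda_{4\ell}(z)$ and $\partial\Lambda_{4\ell}(z+\zeta)$, the segment from $x$ to the corner $z':=z+(4\ell,4\ell)$, and the segment from $z'+\zeta$ to $y$. Their total length is at most
\[
64\ell+|x-y|-\frac r6+\frac{10\,(Nr/100+3r)^2}{N^2r}\le|x-y|-\frac r8 .
\]
Suppose that the endpoints of each segment are connected within distance $\ell$ of it, and that $\Lambda_\ell(z)\leftrightarrow\Lambda_\ell(z+\zeta)$. The last connection meets both closed curves that follow the squares, so $x\leftrightarrow y$.

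Hence, if $z$ is useful, the cost of $x\leftrightarrow y$ is at most the sum of the ten costs plus $\log(1/b')$. The latter term is at most $\kappa r/24$ for large $j$. The ten costs are non-increasing in $p$, so by the FKG inequality for $\PP$ their means do not increase upon conditioning on $z$ being useful. If no point is useful, we use $U_\ell(x,y)$. Altogether, the mean cost of $x\leftrightarrow y$ in $U_{N^2r/2}(x,y)$ is at most
\[
(1-b')^{N'}\kappa|x-y|+N'b'\kappa\Big(|x-y|-\frac r{12}\Big)
\le\kappa|x-y|\Big(1+(N'b')^2-\frac{N'b'}{36N^2}\Big).
\]
Since $b_j\to0$, this is at most $\kappa|x-y|(1-2c_2Nb_j)$ for large $j$.

A general segment of length at least $N^2r$ is split into pieces with lengths in $[N^2r,2N^2r]$. Rounding their endpoints to $\ZZ^2$ multiplies the total length by at most $1+2/(N^2r)\le1+c_2Nb_j$. Now \eqref{eq:subadd} gives \eqref{eq:gain}.

\medskip

\noindent\textbf{Step 3.} Let $l$ be the least integer with $K^l\ge10^4N^2$, so that $l=O(\log N)$. Starting from a large index $j_1=j_1(N)$, we can iterate \eqref{eq:gain} along any residue class modulo $l$, skipping the indices with $b_j<1/L_j$. The condition $\kappa\ge L_j^{-1/2}$ persists, because $c_2Nb_j\le1/2$ for $j\ge j_1$.

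Given $J$, we choose the class that carries the largest part of $\sum_{j_1\le j\le J-l}b_j$. The omitted indices contribute a bounded amount. We conclude that $(L_J/10^4,\kappa)$ is admissible for some
\[
\kappa\le C(N)\exp\Big(-\frac{c_2N}{l}\sum_{j=1}^{J-1}b_j\Big).
\]
Four connections along the sides of $\partial\Lambda_{3L_J/8}$ realize $\cO_{L_J/4}$ within $\An_{L_J/4}$. It remains to take $N$ so large that $c_2N/l\ge a$, and to adjust the constant for small $J$. \ep

\medskip

\noindent\textbf{Proof of Proposition \ref{prop:rich}.} Let $n:=L_J/4$, $\Lambda:=\Lambda_{2n}$ and $\eta_J:=\exp(-C_1\sum_{j<J}\epsilon_j)$. For $x\in B_J$ we have $\Lambda\subset\Lambda_{L_J}(x)$. A monotone coupling of $\phi^0_\Lambda$ and $\phi^1_\Lambda$, together with Lemma \ref{le:X}(a), gives
\[
\Delta_J(x)\le\phi^1_\Lambda(\cO_g(x))-\phi^0_\Lambda(\cO_g(x))\le q^2\sum_{e\in\Lambda_{2g}(x)}\delta_e .
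\]
By Lemma \ref{le:infl}, $\sum_{e\in\Lambda_n}\delta_e\ge c\,n^2\eta_J$ with probability tending to $1$. Here and below, $c>0$ denotes constants that do not depend on $J$ or on the number $A$ introduced next.

We run the process of Lemma \ref{le:tilt} with the single edges of $\Lambda_n$ as blocks. The kernel replaces $p_e$ by $p_e\vee\widetilde p$, with an independent $\widetilde p$ of law $\nu$, so that $H=1$ and $\alpha=1/2$. Fix $A<\infty$, and let $t_*:=A/(16\sqrt M)\ge cA/n$. For large $J$ and every $t\le t_*$, the above lower bound on $\sum\delta_e$ holds for $p(t)$ with probability at least $1/2$.

The coordinates of $p(t)$ are independent, and $\delta_e$ does not depend on $p_e$. Moreover, $\EE[(\widetilde p-p_e(t))^+]\ge e^{-t}\,\EE[(\widetilde p-p_e)^+]$, which is positive because $\nu$ is not a point mass. Lemma \ref{le:X}(a) therefore gives
\[
\EE\big[X_\Lambda(p(t_*))-X_\Lambda(p(0))\big]\ge c\,t_*n^2\eta_J\ge cAn\,\eta_J .
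\]
On the other hand, by Lemma \ref{le:X}(e) and Lemma \ref{le:short} with $a=2C_1$, the left-hand side is at most $(\EE[T_n]\,\EE[T_n^*])^{1/2}\le Cn\,\eta_J$. For large $A$ this is a contradiction. \ep

\section{Decay of the circuit cost}\label{sec:decay}

\begin{proposition}\label{prop:decay}
Suppose that $\theta(\nu)>0$ and $\lim_{s\to\infty}w(s)=\infty$. There is an $\alpha_0>0$ with the following property. For every $\alpha\in(0,1/4]$ and every sufficiently large $\alpha$-rich scale $g$, there is an $\alpha_0$-rich scale $g'\ge g$ with $w(g')\le w(g)/2$.
\end{proposition}

Until the end of its proof we assume the hypotheses, fix $\alpha$, and let $g\to\infty$ along the $\alpha$-rich scales. All other scales are fixed integer multiples of $g$. The symbol $O(1)$ denotes a deterministic bound that may depend on $\alpha$ and on these multiples, but not on $g$. Such terms are negligible in comparison with $w(\cdot)$.

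\begin{definition}\label{def:eff}
An integer $k\ge20\vee\alpha^{-1}$ is \emph{$R$-efficient} if, with $s=kg$ and for all large $g$, the following holds with probability at least $1-\varepsilon_0/4$:
\begin{equation}\label{eq:eff}
\sum_{z\in g\ZZ^2\cap\Lambda_{2s}}\big(c_{\Lambda_{8s}}(\cO_g(z))\wedge w\big)\ge Rk\,(W_s\wedge w)-O(1)\qquad\text{for all }w\ge0 .
\end{equation}
\end{definition}

Let $\mathcal N:=\{z\in g\ZZ^2:s+3g\le|z|_\infty\le2s-2g\}$. By \eqref{eq:subadd}, every nearest-neighbor circuit $\Gamma\subset\mathcal N$ around the origin satisfies
\begin{equation}\label{eq:cut}
W_s\wedge w\le\sum_{z\in\Gamma}\big(c_{\Lambda_{8s}}(\cO_g(z))\wedge w\big).
\end{equation}
Summing over concentric squares shows that every $k\ge20\vee\alpha^{-1}$ is $\frac12$-efficient.

The next three lemmas show that efficiency produces rich scales, that rich scales improve the efficiency, and that high efficiency lowers the cost.

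\begin{lemma}\label{le:AW}
For every $R>0$ there is an $\alpha'=\alpha'(R,\alpha)>0$ such that, if $k$ is $R$-efficient, then $kg$ is $\alpha'$-rich for all large $g$. If $R\ge R_0(\alpha)$, then $\alpha'$ can be taken to be an absolute constant $\alpha_0$.
\end{lemma}

\begin{lemma}\label{le:tort}
For every $R<\infty$, all sufficiently large $k$ are $R$-efficient.
\end{lemma}

\begin{lemma}\label{le:half}
If $R\ge R_1(\alpha)$ and $K_0k$ is $R$-efficient, then $w(K_0kg)\le w(kg)/2$ for all large $g$.
\end{lemma}

Lemmas \ref{le:AW} and \ref{le:half} use the following instance of the process in Lemma \ref{le:tilt}. Let $n$ be a multiple of $g$ with $n\ge g/\alpha$. The blocks are the boxes $\Lambda_{g/\alpha}(z)$, $z\in g\ZZ^2\cap\Lambda_{2n}$. The event
\[
\mathcal R_z:=\big\{\phi^0_{\Lambda_{g/\alpha}(z)}(\cO_{2g}(z))\ge\alpha\big\}
\]
is increasing and has probability at least $\alpha$. By the FKG inequality, $\PP(\cdot\,|\,\mathcal R_z)$ dominates $\PP$. Strassen's theorem thus provides a kernel on the block that only raises the parameters and maps $\PP$ to $\PP(\cdot\,|\,\mathcal R_z)$.

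Here $(n/g)^2\le M\le25(n/g)^2$, and we may take $H=25/\alpha^2$. Hence, for $A\le n/(2g)$, Lemma \ref{le:tilt} applies up to the time
\[
t_*:=\gamma Ag/n,\qquad\gamma:=\alpha^3/1000 .
\]
All blocks lie in $\Lambda_{4n}$. By Lemma \ref{le:X}(e),
\begin{equation}\label{eq:budget}
X_{\Lambda_{8n}}(p(t))-X_{\Lambda_{8n}}(p(0))\le T_{4n},\qquad t\ge0 .
\end{equation}

Suppose that a ring at $z$ changes $p$ into $p'$, and let $\Lambda'$ be any box containing the block. With $B=\Lambda_{2g}(z)$, Lemma \ref{le:X}(c) and $p'\in\mathcal R_z$ give
\[
X_{\Lambda'}(p')\ge X_{\Lambda'}((p')^B)+\log\alpha\ge X_{\Lambda'}(p^B)+\log\alpha .
\]
Applying Lemma \ref{le:X}(b) to $\cO_g(z)$, we obtain
\begin{equation}\label{eq:kick}
X_{\Lambda'}(p')-X_{\Lambda'}(p)\ge c_{\Lambda'}(\cO_g(z))-h_g(z)+\log\alpha,
\end{equation}
where the right-hand side is evaluated at $p$.

\medskip

\noindent\textbf{Proof of Lemma \ref{le:AW}. Step 1.} Let $s=kg$ and $w=w(s)$. Let $A\ge1$ be specified below, let $K\ge K_0\vee2A$ be large depending only on $A$, and run the process with $n=Ks$. Consider the points $x\in20s\ZZ^2\cap\Lambda_n$, whose number lies between $(K/20)^2$ and $K^2$, and set
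\[
S:=\sum_x\ \sum_{z\in g\ZZ^2\cap\Lambda_{2s}(x)}\rho(z),\qquad \rho(z):=c_{\Lambda_{8s}(x)}(\cO_g(z))\wedge w .
\]
Under $\PP$, the inner sums are independent. By \eqref{eq:eff} and $\PP(W_s\ge w)\ge\varepsilon_0$, each of them is at least $Rkw/2$ with probability at least $3\varepsilon_0/4$, once $g$ is large. By Chebyshev's inequality,
\begin{equation}\label{eq:Slarge}
S\ge c_3K^2Rkw
\end{equation}
with probability at least $1-C/K^2$, where $c_3$ and $C$ are absolute. By Lemma \ref{le:tilt}, we can choose $K$ so that $p(t)$ satisfies \eqref{eq:Slarge} with probability at least $9/10$, for every $t\le t_*$.

Let $\cG$ be the event that $p(0)$ satisfies $T_{4n}\le400Kw$, as well as $h_g(z)\le1$ and $h_{3s}(x)\le1$ for all the points $z$ and $x$ above. By Lemmas \ref{le:wired} and \ref{le:ring}, it has probability at least $9/10$ for large $g$. On $\cG$, the same bounds hold for every $p(t)$.

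\medskip

\noindent\textbf{Step 2.} Let $\tau$ be the first time $t\ge0$ at which $\phi^0_{\Lambda_{8n},p(t)}(\cA_{3s}(x))>1/2$ for some $x$. Consider a ring at a point $z\in\Lambda_{2s}(x)$ strictly before $\tau$. Its block lies in $\Lambda_{3s}(x)$. We apply Lemma \ref{le:X}(d), with $B=\Lambda_{3s}(x)$ and $\Lambda'=\Lambda_{8s}(x)$, and then \eqref{eq:kick}. This shows that, on $\cG$, the ring increases $X_{\Lambda_{8n}}$ by at least $(\rho(z)-O(1))^+$, with $\rho(z)$ evaluated just before the ring.

For a ring at the time $\tau$ itself, we only use $\rho(z)\le w$. By \eqref{eq:budget}, the sum of $(\rho(z)-O(1))^+$ over all these rings in $[0,\tau\wedge t_*]$ is at most $401Kw$ on $\cG$. Compensating the Poisson clocks, we get
\[
\EE\Big[\bone_{\cG}\int_0^{\tau\wedge t_*}\big(S(p(t))-O(1)\big)^+\,\mathrm dt\Big]\le401Kw .
\]
Suppose that $\tau>t_*$ with probability at least $1/2$. Then the left-hand side is at least
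\[
\tfrac3{10}\,t_*\,c_3K^2Rkw-O(1)=\tfrac3{10}\,c_3\gamma AR\,Kw-O(1).
\]
We choose $A:=1\vee(2000/(c_3\gamma R))$. Since $w\to\infty$, this is impossible for large $g$.

\medskip

\noindent\textbf{Step 3.} Thus, $\tau\le t_*$ with probability at least $1/2$. The event defining $\tau$ is increasing, so it then holds for $p(t_*)$. By Lemma \ref{le:tilt}, its $\PP$-probability is at least $e^{-A^2}/4$. A union bound over $x$ gives
\[
\EE\big[\phi^0_{\Lambda_{9Ks}}(\cA_{3s})\big]\ge e^{-A^2}/(8K^2).
\]
The event $\cA_{3s}$ implies $\cA_s(y)$ for one of a bounded number of points $y\in\partial\Lambda_{3s}$. By Lemma \ref{le:free}, the scale $s$ is $\alpha'$-rich, with $\alpha'$ depending only on $A$. Finally, $A=1$ when $R\ge R_0(\alpha):=2000/(c_3\gamma)$. \ep

\medskip

The next proof is a finite-scale version of the tortuosity argument of \cite{AB}.

\medskip

\noindent\textbf{Proof of Lemma \ref{le:tort}. Step 1.} Let $\alpha_1:=\alpha'(1/2,\alpha)$ and fix an integer $I\ge1$. For large $k$, put
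\[
s:=kg,\qquad L:=\lfloor k^{1/(I+1)}\rfloor,\qquad r_i:=L^ig,\quad 1\le i\le I .
\]
By Lemma \ref{le:AW}, every $r_i$ is $\alpha_1$-rich for large $g$. For $r\in\{r_1,\ldots,r_I\}$, call $y\in\ZZ^2$ an \emph{$r$-obstacle} if $\phi^0_{\Lambda_{r/\alpha_1}(y)}(\cO_{2r}(y))\ge\alpha_1$. This has probability at least $\alpha_1$.

Let $\ell\ge6\vee\alpha_1^{-1}$, and tile the plane by squares of side $\ell r/2$. Call a square \emph{good} if every segment of length $\ell r$ starting in it has an $r$-obstacle within distance $r/2$ of its middle third. Up to an error of $r/4$ there are $O(\ell^4)$ such segments, and each of them offers of the order of $\alpha_1\ell$ independent trials. Hence, the probability that a square is good tends to $1$ as $\ell\to\infty$, uniformly in large $r$. Measured in squares, the range of dependence is bounded by an absolute constant.

We can therefore fix $\ell=\ell(\alpha_1)$ so that a Peierls estimate gives the following, outside an event of probability at most $CIk^22^{-L/(4\ell)}$. For each of the $I$ values of $r$, take any sequence of at least $L/(4\ell)$ distinct squares meeting $\Lambda_{2s}$, in which consecutive squares are within distance $\ell r$. Then at least half of these squares are good. For large $k$, the exceptional probability is less than $\varepsilon_0/8$.

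\medskip

\noindent\textbf{Step 2.} On this event, consider a polygonal curve in $\Lambda_{2s}$ that stays at distance at least $r$ from all $r$-obstacles, and whose endpoints are at a distance $d\ge Lr/2$. We claim that it contains points, in order and with consecutive distances at least $r$, whose consecutive distances sum to at least $(1+c_4)d$, where $c_4:=1/(12\ell^2)$.

Let $x_0$ be the starting point. As long as the endpoint is at distance at least $\ell r$ from $x_i$, let $x_{i+1}$ be the last point of the curve at distance $\ell r$ from $x_i$. This gives at least $d/(\ell r)-1\ge L/(4\ell)$ steps. The points $x_i$ are at mutual distances at least $\ell r$, so they lie in distinct squares, and at least half of the steps start in good squares.

For such a step, let $y$ be an obstacle within $r/2$ of the middle third of $[x_i,x_{i+1}]$. Between $x_i$ and $x_{i+1}$, the curve crosses the line through $y$ perpendicular to this segment. It does so at a point $v$ whose distance from the line of the segment is at least $r/2$. Then $|x_i-v|$ and $|v-x_{i+1}|$ are at least $\ell r/4\ge r$, and
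\[
|x_i-v|+|v-x_{i+1}|\ge r\sqrt{\ell^2+1}\ge\ell r(1+4c_4).
\]
Inserting these points $v$ gives a sum of at least $(d-\ell r)(1+2c_4)$. This proves the claim for large $L$.

\medskip

\noindent\textbf{Step 3.} Call $z\in\mathcal N$ \emph{covered} if $\Lambda_{2g}(z)\subset\Lambda_{2r_i}(y)$ for some $i$ and some $r_i$-obstacle $y$. For large $k$ we then have $\Lambda_{r_i/\alpha_1}(y)\subset\Lambda_{8s}$, and the first inequality in \eqref{eq:shield} gives
\[
c_{\Lambda_{8s}}(\cO_g(z))\le h_g(z)-\log\alpha_1 .
\]
By Lemma \ref{le:wired}, the total cost of the covered sites is $O(1)$ with probability tending to $1$.

Consider a $*$-path of uncovered sites across $\mathcal N$. Its linear interpolation stays at distance at least $r_i$ from all $r_i$-obstacles, for every $i$, and its endpoints are at distance at least $s/2\ge Lr_I/2$. We apply Step 2 with $r=r_I$, then with $r=r_{I-1}$ to each of the resulting pieces, and so on. The curve therefore has length at least $(1+c_4)^Is/2$, and the path has at least $D:=\lfloor(1+c_4)^Ik/3\rfloor$ sites.

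For $1\le i\le D$, let $\mathcal N_i$ be the set of uncovered sites whose shortest uncovered $*$-path to the inner side of $\mathcal N$ has exactly $i$ sites. Every $*$-path across $\mathcal N$ contains a covered site or a site of $\mathcal N_i$. Hence, there is a circuit $\Gamma_i$ made of such sites. The sets $\mathcal N_i$ are disjoint, so summing \eqref{eq:cut} over $\Gamma_1,\ldots,\Gamma_D$ gives \eqref{eq:eff} with $R=(1+c_4)^I/4$. Since $c_4$ does not depend on $I$, the lemma follows. \ep

\medskip

\noindent\textbf{Proof of Lemma \ref{le:half}.} Let $s=kg$ and $n=K_0s$, and suppose that $w(n)>w(s)/2$. By \eqref{eq:eff} at the scale $n$,
\begin{equation}\label{eq:S2}
\sum_{z\in g\ZZ^2\cap\Lambda_{2n}}c_{\Lambda_{8n}}(\cO_g(z))\ge\frac{Rn}{2g}\,w(s)-O(1)
\end{equation}
with probability at least $3\varepsilon_0/4$. We run the process with $A=\varepsilon_0/8$. Let $\cG$ be the event that $p(0)$ satisfies $T_{4n}\le400K_0w(s)$ and $h_g(z)\le1$ for all $z$ in the sum. For large $g$, it has probability at least $1-\varepsilon_0/8$.

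By Lemma \ref{le:tilt}, for every $t\le t_*$, the probability that $\cG$ occurs and $p(t)$ satisfies \eqref{eq:S2} is at least $\varepsilon_0/2$. All increments of $X_{\Lambda_{8n}}$ are non-negative. Combining \eqref{eq:kick}, for $\Lambda'=\Lambda_{8n}$, with \eqref{eq:budget}, we get
\[
\frac{\varepsilon_0}{4}\,\gamma AR\,w(s)-O(1)\le400K_0\,w(s).
\]
This fails for large $g$ if $R\ge R_1(\alpha):=2000K_0/(\varepsilon_0\gamma A)$. \ep

\medskip

\noindent\textbf{Proof of Proposition \ref{prop:decay}.} Let $R:=R_0(\alpha)\vee R_1(\alpha)$. By Lemma \ref{le:tort}, there is a $k_1\ge K_0$ such that every $k\ge k_1$ is $R$-efficient. Choose $l$ with $2^l\ge200k_1$, and set $g':=K_0^lk_1g$. For large $g$, this scale is $\alpha_0$-rich by Lemma \ref{le:AW}. By Lemma \ref{le:half} and \eqref{eq:growth},
\[
w(g')\le2^{-l}w(k_1g)\le2^{-l}\,100k_1\,w(g)\le w(g)/2 .
\]
This proves the proposition. \ep

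\medskip

It remains to collect the results.

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:finite}.} By Lemma \ref{le:reduce}, it suffices to exclude that $w(s)\to\infty$. If this were the case, Propositions \ref{prop:rich} and \ref{prop:decay} would give arbitrarily large $\alpha_0$-rich scales. Start from one of them, so large that Proposition \ref{prop:decay} applies with $\alpha=\alpha_0$ and that $w\ge1$ from there on. Iterating the proposition then drives $w$ below $1$, a contradiction. \ep

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:cont}.} Averaged finite-volume probabilities are continuous in $\nu$, and
\[
\theta(\nu)=\inf_n\,\EE\big[\phi^1_{\Lambda_n}(0\leftrightarrow\partial\Lambda_n)\big].
\]
Hence, $\theta$ is upper semicontinuous, and we may assume that $\theta(\nu)>0$.

Given $\varepsilon>0$, Theorem \ref{thm:finite} provides an $n$ with $\EE[\phi^0_{\Lambda_{8n}}(\cO_n)]>1-\varepsilon$. Let $\cE$ be the increasing event that the origin is connected to a circuit realizing $\cO_n$. Conditioning on the outermost such circuit gives $\phi^0_{\Lambda_{8n}}(\cE)\ge\phi^0_{\Lambda_{8n}}(\cO_n)\,\phi^1(0\leftrightarrow\infty)$. Consequently, $\EE[\phi^0_{\Lambda_{8n}}(\cE)]>\theta(\nu)-\varepsilon$. Both strict inequalities persist when the averages are taken with a law $\nu'$ close to $\nu$.

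Let $\mathbf P'$ be the average of $\phi^0_p$ under $\nu'$. Take $l$ points $x\in n\ZZ^2$ with disjoint boxes $\Lambda_{8n}(x)$. By the domain Markov property and the independence of the environment, all the events $\cO_n(x)$ fail with $\mathbf P'$-probability at most $\varepsilon^l$. By a Peierls estimate, with probability at least $1-C\varepsilon^c$ there is an infinite nearest-neighbor path in $n\ZZ^2$ from the origin along which these events occur. Here $c,C$ are absolute. If, in addition, $\cE$ occurs, then $0\leftrightarrow\infty$. Thus,
\[
\theta(\nu')\ge\mathbf P'(0\leftrightarrow\infty)\ge\theta(\nu)-\varepsilon-C\varepsilon^c ,
\]
which is the required lower semicontinuity. \ep

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:potts}.} Let $\nu_\beta$ be the law of $1-e^{-\beta J_e}$. The Edwards--Sokal coupling (see \cite{Gri}) gives $m(\beta)=(1-1/q)\,\theta(\nu_\beta)$. The map $\beta\mapsto\nu_\beta$ is weakly continuous, and $\nu_\beta$ is not a point mass for $\beta>0$. Hence, $m$ is continuous on $(0,\infty)$ by Theorem \ref{thm:cont}. Continuity at $0$ follows from $m(0)=0$ and the upper semicontinuity of $\theta$. \ep

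\end{document}
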